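\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Div}{div}

\title{Asymmetric Pitchforks and Translating Trombones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complete, embedded, simply connected translators of entropy $3$ contained in a slab of $\R^3$. They form a two-parameter family, whose symmetric members are the pitchforks. More generally, we construct translating analogues of the ancient trombones of Angenent--You, of every integer entropy at least $3$, and prove that they are determined by their asymptotic data. The proofs use a conjugate function on a flat cone and Morse--Rad\'o theory. As an application, we classify the complete translators in a slab that are graphs in an arbitrary direction.
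\end{abstract}

\section{Introduction}

A surface $\Sigma\subset\R^3$ is a \emph{translator} if the family $\Sigma-s\ee_3$ moves by mean curvature, that is, if $\vec H=-\ee_3^\perp$. Translators model Type II singularities of the flow, and they are the minimal surfaces of Ilmanen's metric $e^{-z}\delta_{ij}$ \cite{Ilm}. A translator is \emph{collapsed} if it lies in a slab, which we always take to be of the form $\{|y|\le C\}$.

The complete translators that are graphs over a horizontal domain were classified in \cite{SX,HIMW}. The collapsed ones are the (possibly tilted) grim reapers and the $\Delta$-wings. The next simplest collapsed examples are the \emph{pitchforks} of Hoffman--Mart\'in--White \cite{HMW1}. For $w\ge\pi$, the pitchfork of width $w$ consists of a graph over $\R\times(0,w)$ bounded by the $z$-axis, together with its Schwarz reflection in that axis. Mart\'in--S\'aez--Tsiamis \cite{MST} proved that it is unique, and with White \cite{MSTW} they completed the classification of semigraphical translators.

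Gama--Mart\'in--M\o ller \cite{GMM1} removed the graphical hypothesis from this uniqueness theorem. They showed that a complete, embedded, simply connected, collapsed translator of entropy $3$ is a pitchfork, \emph{provided that it contains a vertical line}. Below entropy $3$ no symmetry is needed, and only planes, grim reapers and $\Delta$-wings occur. This is due to Chini \cite{Chi} for simply connected surfaces, and to \cite{GMM3} for finite genus.

We remove the vertical line, and find that new examples appear. By \cite{GMM2}, a complete, embedded, collapsed translator of finite genus and finite entropy $n+1$ converges, as $z\to-\infty$, to planes $\{y=a_j\}$ with $a_0\le\dots\le a_n$. We call the $a_j$ its \emph{walls}.

\begin{theorem}[Entropy three]\label{thm:three}
For all $w_1,w_2\ge\pi$ there is a complete, embedded, simply connected, collapsed translator $\cP_{w_1,w_2}$ with walls $-w_1,0,w_2$. Every complete, embedded, simply connected, collapsed translator of entropy $3$ is one of these, up to a translation and the reflection $x\mapsto-x$. The surface $\cP_{w,w}$ is the pitchfork of width $w$. If $w_1\ne w_2$, then $\cP_{w_1,w_2}$ contains no vertical line.
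\end{theorem}

This is the first case of a classification in every entropy. A \emph{trombone} is a complete graph $x=v(y,z)$ that resembles, far down, a row of $n\ge2$ grim reapers pointing alternately to the right and to the left. Each of its $n-1$ interior walls carries a real parameter $p_j$; see Definitions \ref{def:trombone} and \ref{def:param}.

\begin{theorem}[Existence and uniqueness]\label{thm:moduli}
Let $n\ge2$, let $a_0<\dots<a_n$ satisfy $a_i-a_{i-1}\ge\pi$, and let $p\in\R^{n-1}$. Up to translation in $x$, there is exactly one trombone with walls $a_0,\dots,a_n$ and parameters $p$. Its entropy is $n+1$.
\end{theorem}

\begin{theorem}[Classification]\label{thm:class}
For a complete, embedded, simply connected, collapsed translator $\Sigma$ of finite entropy, the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item consecutive walls of $\Sigma$ are at distance at least $\pi$;
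\item $\Sigma$ is area-minimizing in Ilmanen's metric;
\item $\Sigma$ is a graph in some direction;
\item $\Sigma$ is a vertical plane, a grim reaper, a $\Delta$-wing or, up to $x\mapsto-x$, a trombone.
\end{enumerate}
\end{theorem}

Trombones are named after the ancient curve shortening flows of Angenent--You \cite{AY}, and Theorem \ref{thm:class} is modeled on the classification of such flows by Choi--Seo--Su--Zhao \cite{CSSZ}. Our main tools are the conjugate function of Jenkins--Serrin \cite{JS} and the divergence lines of Mazet \cite{Maz}; see \cite{GHLM,DMN,DLM} for related work on Killing graphs. We count arcs as in \cite{HMW2,GMM1}, and we borrow from \cite{MST} the idea of shifting one solution across the slab before comparing it with another.

\subsection{Definitions and Preliminaries}

Let $\nu=(\nu_1,\nu_2,\nu_3)$ be the unit normal of a translator and let $\cL=\Delta-\nabla z\cdot\nabla$. Then $\cL x=\cL y=0$ and $\cL z=-1$, and each $\nu_i$ solves $\cL\nu_i+|A|^2\nu_i=0$. The \emph{grim reapers} over $\{a<y<a+\kappa\pi\}$, where $\kappa\ge1$, are the surfaces
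\[
z=\kappa^2\log\sin\frac{y-a}{\kappa}\pm tx+c,\qquad t=\sqrt{\kappa^2-1}.
\]
A graph $x=v(y,z)$ is a translator if and only if
\begin{equation}\label{eq:main}
\Div(e^{-z}V)=0,\qquad V=(V^y,V^z):=\frac{Dv}{\sqrt{1+|Dv|^2}}.
\end{equation}

Fix $n\ge2$ and $a_0<\dots<a_n$ with $a_i-a_{i-1}=\kappa_i\pi\ge\pi$, and let $S=(a_0,a_n)\times\R$. The $i$-th \emph{gap} is the region $a_{i-1}<y<a_i$. Its midline is $y=m_i$, its slope is $t_i=\sqrt{\kappa_i^2-1}$, and it is \emph{wide} if $t_i>0$. Let $\Theta(y)$ be affine on each gap with $\Theta(a_j)=j\pi$, and let $h=\cos\Theta$, a $C^1$ function. Over a wide gap,
\[
g_i(y,z)=\frac{(-1)^{i-1}}{t_i}\left(\kappa_i^2\log|\sin\Theta(y)|-z\right)
\]
describes a grim reaper, whose field $V$ equals $(h,h')$.

\begin{definition}[Trombone]\label{def:trombone}
A \emph{trombone} with walls $a_0,\dots,a_n$ is a solution $v:S\to\R$ of \eqref{eq:main} with properly embedded graph, such that $V(y,z)\to(h(y),h'(y))$ as $z\to-\infty$, locally uniformly in $y\in(a_0,a_n)$.
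\end{definition}

\begin{definition}[Parameters]\label{def:param}
For a wide gap $i$ and for $0<j<n$, set
\[
c_i=\lim_{z\to-\infty}(v-g_i)(m_i,z),\qquad d_j=\int_{\R}e^{-z}\left(1-(-1)^jV^y(a_j,z)\right)dz\in(0,\infty].
\]
Let $J=\{j:0<j<n,\ t_jt_{j+1}=0\}$. The \emph{parameters} of $v$ are
\[
p_j=(-1)^j\,\frac{c_{j+1}-c_j}{t_j^{-1}+t_{j+1}^{-1}}\quad(j\notin J),\qquad p_j=-\log d_j\quad(j\in J).
\]
\end{definition}

Lemmas \ref{lem:decay} and \ref{lem:shift} will show that these are real numbers. For $j\notin J$, the number $p_j$ is the height at which the ridges of two neighboring grim reapers cross when projected to the $(x,z)$-plane. Translating a trombone by $s\ee_3$ adds $s$ to every $p_j$.

We use the following known facts.
\begin{enumerate}[(F1)]
\item \cite{SX,HIMW} A connected, properly embedded, collapsed translator with $\nu_3\neq0$ is a grim reaper or a $\Delta$-wing. A $\Delta$-wing is a strictly concave graph over a strip of width $\kappa\pi>\pi$, symmetric about its midline, with a highest point and with $|z_x|\le\sqrt{\kappa^2-1}$.
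\item \cite[Theorem A]{GMM2} Let $\Sigma$ be a complete, embedded, collapsed translator of finite genus and finite entropy $\lambda$. Then $\Sigma$ is proper. As $s\to\infty$, $\Sigma+s\ee_3$ converges locally smoothly to $\lambda$ planes parallel to the slab, and $\Sigma-s\ee_3$ converges to finitely many such planes, possibly none. Planes are counted with multiplicity.
\item \cite[\S3]{GMM1} A complete, connected, collapsed translator that is a graph in some direction is simply connected and area-minimizing, and it has finite entropy.
\item Solutions of \eqref{eq:main} are minimal Killing graphs. They satisfy the comparison principle, local area bounds, interior gradient estimates, and curvature estimates away from their boundary \cite{Sch}, with constants invariant under translations. The Dirichlet problem is solvable on small discs, so Perron's method applies \cite{DMN}.
\item \cite{HMW2} Suppose that the level sets of a submersion $F$ are translators, and that $F$ is nonconstant on a connected translator $\Sigma$. Then the critical points of $F|_\Sigma$ are isolated saddles. At least four level arcs leave each of them, and they persist under perturbations of $F$ and $\Sigma$.
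\end{enumerate}

\section{Uniqueness of Trombones}

\subsection{Setup and proof technique}

Put $r=e^{-z}$. The metric $e^{-2z}(dy^2+dz^2)=dr^2+r^2dy^2$ is flat, so $S$ is a sector of angle $a_n-a_0$ with vertex $O=\{r=0\}$. Geodesics, slopes and Lipschitz constants in the $(y,z)$-plane refer to this metric. The geodesics are the \emph{rays} $y=\mathrm{const}$ and the \emph{lines} $r\cos(y-b)=\mathrm{const}$, and each line spans an angle $\pi$. The cylinders over them in the $x$-direction are the vertical planes and the untilted grim reapers.

By \eqref{eq:main}, a solution $v$ on a simply connected domain has a \emph{conjugate function} $\psi$, defined by
\[
\psi_r=V^y,\qquad \psi_y=rV^z.
\]
Its flat gradient $\nabla\psi$ has length $|V|<1$ and is tangent to the level curves of $v$. It solves
\begin{equation}\label{eq:dual}
\Div\left(\frac{\nabla\psi}{r\sqrt{1-|\nabla\psi|^2}}\right)=0
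\end{equation}
in the flat metric, so differences of conjugate functions obey the strong maximum principle. On a sector, $\psi$ extends continuously to the closure, and we normalize $\psi(O)=0$. Then $|\psi|\le r$. Translating the graph by $(\log R)\ee_3$ replaces $\psi$ by $\psi(Rr,y)/R$.

We will use an elementary rigidity property:
\begin{equation}\label{eq:affine}
\parbox{0.83\textwidth}{a $1$-Lipschitz function on a convex planar set is affine, with gradient of length $1$, if it has unit slope along an entire line.}
\end{equation}
Indeed, if $f(s,0)=s$ for all $s$, then $s-|(X-s,Y)|\le f(X,Y)\le|(X+s,Y)|-s$, and letting $s\to\infty$ gives $f=X$.

\begin{lemma}[Divergence lines]\label{lem:div}
Let $v_k$ be solutions defined on any given compact subset of a domain $\Omega$ for large $k$, and suppose that $\psi_k\to\psi$ locally uniformly. If $q_k\to q\in\Omega$ and $|Dv_k(q_k)|\to\infty$, then a subsequence of the level curves through $q_k$ converges to a maximal geodesic $\gamma$ of $\Omega$. Along these curves $|Dv_k|\to\infty$, and $\psi$ increases at unit rate along $\gamma$ in the direction $\lim\nabla\psi_k(q_k)$. Consequently:
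\begin{enumerate}[\upshape(a)]
\item if no such $\gamma$ occurs, then $v_k$ subconverges smoothly after subtracting constants;
\item if $\psi\in C^1$, then $\nabla\psi_k\to\nabla\psi$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate the graphs in $x$ so that they pass through $(0,q_k)$, and take a pointed limit using (F4). On the limit, $\nu_1$ does not change sign and vanishes at a point, so it vanishes identically. The limit is therefore the cylinder over a maximal geodesic. Along the level curves, $\nabla\psi_k$ is tangent and its length tends to $1$. This proves the first part.

If instead $|Dv_k(q_k)|$ is bounded, the curvature estimate gives smooth subconvergence of $v_k-v_k(q)$ near $q$. Statements (a) and (b) follow from this dichotomy.
\end{proof}

\begin{lemma}[Domains of complete graphs]\label{lem:domain}
Suppose that the graph of $v:\Omega\to\R$ is a connected, properly embedded, collapsed translator. Then $\Omega=(a,b)\times\R$. Moreover, $\psi(r,a)=\mp r$ if $v\to\pm\infty$ at $y=a$, and $\psi(r,b)=\pm r$ if $v\to\pm\infty$ at $y=b$.
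\end{lemma}

\begin{proof}
Let $q_k\to q\in\partial\Omega$. Then $|v(q_k)|\to\infty$, and $|Dv(q_k)|\to\infty$ by the curvature estimate. As in Lemma \ref{lem:div}, the level curves through $q_k$ subconverge to a ray or a line, which lies in $\partial\Omega$. Two such geodesics cannot cross, because level curves of different values are disjoint.

Suppose that one of them is a line, and let $H$ be the open sector of angle $\pi$ containing it. Any other boundary geodesic that enters $H$ is a parallel line. Hence a component of $\Omega\cap H$ is a convex set bounded by a line in $\partial\Omega\cap H$. The conjugate function on this component has unit slope along that line, so \eqref{eq:affine} contradicts $|\nabla\psi|<1$.

Thus $\partial\Omega$ consists of rays, along which $\psi$ has unit slope. To find its sign, choose the $q_k$ so that $v_y(q_k)$ has the sign forced by the infinite boundary value.
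\end{proof}

We also note that limits of graphs remain proper:
\begin{equation}\label{eq:proper}
\parbox{0.83\textwidth}{if solutions $v_k$ on rectangles or strips converging to $S$ tend to $v:S\to\R$, and the boundaries of their graphs leave every compact set, then the graph of $v$ is properly embedded.}
\end{equation}
Indeed, by (F4) the graphs subconverge to a properly embedded translator in the closed slab. A component that touches a boundary plane equals that plane. The remaining part is the graph of $v$.

\subsection{Asymptotics of trombones}

The limit condition in Definition \ref{def:trombone} is equivalent to
\begin{equation}\label{eq:blowdown}
\psi(r,y)/r\to h(y)\quad\text{uniformly as }r\to\infty.
\end{equation}
One direction follows by integrating $\psi_r$, and the other by applying Lemma \ref{lem:div}(b) to $\psi(Rr,y)/R$. We call a sequence of trombones \emph{tight} if their walls converge and \eqref{eq:blowdown} holds uniformly along the sequence. By Lemma \ref{lem:div}(b), the convergence of $V$ on compact subintervals is then uniform along the sequence too.

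Define the \emph{deficits}
\[
\delta_j(r)=r-(-1)^j\psi(r,a_j).
\]
By Lemma \ref{lem:domain}, $\delta_0=\delta_n=0$. For $0<j<n$, the function $\delta_j$ increases from $0$ to $d_j$, and $0<\delta_j'<2$.

\begin{lemma}[Deficits control $\psi$]\label{lem:control}
Let $0<\ve<1$ and $M\ge0$. If $\delta_j(r)\le\ve r+M$ for all $j$ and $r$, then $|\psi-rh|\le2\sqrt\ve\,r+M$.
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the lower bound on an odd gap $i$, where $h$ decreases from $1$ to $-1$. Choose $\eta$ with $\cos(\eta/\kappa_i)=1-\ve$, so that $\eta/\kappa_i\le2\sqrt\ve$. Consider
\[
\psi(r,y)-rh(y+\eta)+M\qquad\text{on }a_{i-1}\le y\le a_i-\eta.
\]
This function is nonnegative on both sides of the sector and, by \eqref{eq:blowdown}, for large $r$. It has no negative interior minimum. For $\kappa_i>1$ this is the maximum principle for \eqref{eq:dual}, and for $\kappa_i=1$ it holds because $|\nabla\psi|<1=|\nabla(rh)|$. Thus $\psi\ge rh-2\sqrt\ve\,r-M$ on this sector. On the rest of the gap, $\psi\ge-r\ge rh-\ve r$.
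\end{proof}

\begin{lemma}[Decay along a wall]\label{lem:decay}
Let $0<j<n$, $\tau>t_j$ and $\tau'>t_{j+1}$. Then
\[
\delta_j'(r)\le Cr^{-2/(1+\tau\tau')}\qquad\text{for }r\ge1.
\]
In particular, $d_j<\infty$ if $t_jt_{j+1}<1$. The constant $C$ is uniform for the tail of a tight sequence whose limiting slopes satisfy the same strict inequalities.
\end{lemma}

\begin{proof}
By symmetry, let $j$ be even and $a_j=0$. As $z\to-\infty$, we have $-v_z\to1/t_{j+1}\in(0,\infty]$ on gap $j+1$, and $v_z\to1/t_j$ on gap $j$. After a vertical translation, which is uniform along a tight sequence, we may assume that for $z\le0$,
\[
v_y>0\ \text{ on }|y|\le1,\qquad -v_z(1,z)\ge1/\tau',\qquad v_z(-1,z)\ge1/\tau.
\]
Normalize $v(0,0)=0$. Put $\kappa=\sqrt{1+\tau'^2}$ and $G=(\kappa^2\log\sin(y/\kappa)-z)/\tau'$.

For small $\eta>0$, compare $v(y,z)$ with $G(y-\eta,z)\le-z/\tau'$ on $(\eta,1]\times(-\infty,0]$. The function $v$ is the larger one on $z=0$, on $y=1$, and near $y=\eta$. It is also larger for $z\ll0$, where $v(y,z)\ge v(\eta,z)\ge-z/\tau'$. By the comparison principle, and letting $\eta\to0$, we get $v\ge G$ on $(0,1]\times(-\infty,0]$. The same argument applies on the other side of the wall. Hence the points of the graph with $|y|\le1$ and $z\le0$ satisfy
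\[
-C\exp\frac{z-\tau x}{1+\tau^2}\le y\le C\exp\frac{z+\tau'x}{1+\tau'^2}.
\]

Let $P=(x,0,z)$ be a point of the graph with $z\le-1$. The graph has bounded curvature and $\cL y=0$. Apply the gradient estimate for nonnegative solutions to $\sup y-y$ and to $y-\inf y$, on an intrinsic disc of fixed radius about $P$. It bounds $|\nabla y|(P)$ by a constant times each of the two exponentials. The convex combination of the two exponents in which $x$ cancels is $z/(1+\tau\tau')$. Therefore, at $P$,
\[
\delta_j'=1-|\nu_2|\le|\nabla y|^2\le Ce^{2z/(1+\tau\tau')}.\qedhere
\]
\end{proof}

\begin{lemma}[Convergence to grim reapers]\label{lem:shift}
On a wide gap, $v-g_i$ converges to a real constant $c_i$ as $z\to-\infty$, locally uniformly in $y$. The convergence is uniform for the tail of a tight sequence whose limiting $i$-th gap is wide.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:decay}, there is $\sigma\in(0,\frac12)$ such that $\delta_j(r)\le Cr^{1-2\sigma}$ for all $j$ and $r$. For large $R$, Lemma \ref{lem:control} with $\ve=CR^{-2\sigma}$ and $M=CR^{1-2\sigma}$ gives $|\psi(R,y)/R-h(y)|\le CR^{-\sigma}$.

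On compact subsets of the gap, $\psi(Rr,y)/R$ and $rh$ solve \eqref{eq:dual} with gradients bounded away from length $1$. Interior estimates for their difference give $|D(v-g_i)|\le Ce^{\sigma z}$, which is integrable as $z\to-\infty$.
\end{proof}

\subsection{Uniqueness of trombones}

\begin{proposition}[Uniqueness]\label{prop:unique}
Two trombones with the same walls and the same parameters differ by a constant.
\end{proposition}

\begin{proof}
Call them $v_1,v_2$, and put $u=v_1-v_2$ and $\phi=\psi_1-\psi_2$. Then
\[
d\phi\wedge du=e^{-z}\,(V_1-V_2)\cdot Du\;dy\wedge dz,
\]
which is positive wherever $Du\ne0$.

Cut $S$ into \emph{blocks} along the walls $a_j$ with $j\in J$. A block $B$ is either one gap of width $\pi$ or a string of wide gaps. In the second case, since the parameters agree, $u$ tends to a single constant $\sigma_B$ on all gaps of $B$ as $z\to-\infty$. Along each cutting wall, $\phi$ tends to $0$ at both ends, because the $d_j$ agree.

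Suppose that $u$ is not constant. Then $(u,\phi)$ is a local diffeomorphism somewhere. So there is a point $q$ such that $Du(q)\ne0$, $\phi(q)\neq0$, and $u(q)\ne\sigma_B$ for every $B$. Relabeling, we may assume $\phi(q)>0$. Choose smooth nondecreasing functions $\chi$ and $P$ as follows:
\begin{itemize}
\item $\chi$ rises from $0$ to $1$ within a compact interval that avoids the $\sigma_B$, and $\chi'(u(q))>0$;
\item $P'$ has compact support in $(\theta,\infty)$ for some $\theta>0$, and $P'(\phi(q))>0$.
\end{itemize}
Put $\chi_B=\chi(\sigma_B)$, or $\chi_B=0$ if $B$ is a gap of width $\pi$. On $B$ define
\[
\alpha=(\chi_B-\chi(u))\,d(P\circ\phi),\qquad\text{so that}\qquad d\alpha=\chi'(u)P'(\phi)\,d\phi\wedge du\ge0.
\]
Now cut the blocks into \emph{pieces} along the midlines of the wide gaps.

\begin{claim*}
For each piece $T=(y_-,y_+)\times\R$,
\[
\int_Td\alpha\le\int_{y=y_+}\alpha-\int_{y=y_-}\alpha.
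\]
Here the sides are oriented upward, and a term on $y=a_0$ or $y=a_n$ is read as zero.
\end{claim*}

The claim finishes the proof. When we sum over the pieces, the terms on midlines cancel. A wall between blocks $B$ and $B'$ contributes $(\chi_B-\chi_{B'})\int d(P\circ\phi)=0$. Thus $\int_Sd\alpha\le0$, whereas $d\alpha>0$ at $q$.

To prove the claim, fix a small $\eta>0$ and work on $y_-\le y\le y_+-\eta$. Replace exactly one of $v_1,v_2$ by its shift $v_l(y+\eta,z)$, and write $u^\eta,\phi^\eta,\alpha^\eta$ for the resulting objects. We will choose which one to shift so that:
\begin{enumerate}[(1)]
\item $\alpha^\eta=0$ on the whole piece for $z\ll0$;
\item on its two sides, $\alpha^\eta=0$ for $z\le z_*$, with $z_*$ independent of $\eta$;
\item $\alpha^\eta=0$ near a side that comes from $a_0$ or $a_n$.
\end{enumerate}
Since $|\alpha^\eta|\le Ce^{-z}$, Stokes' theorem then has no boundary term at $z=\pm\infty$. The claim follows as $\eta\to0$, by Fatou's lemma on the left and dominated convergence on the right.

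On a side that comes from a midline, (2) holds for either choice, by Lemma \ref{lem:shift}. There are two kinds of pieces.

\emph{Pieces inside one gap.} Here $h$ is strictly monotone on $[y_-,y_+]$. Shift $v_2$ if $h$ increases, and shift $v_1$ if $h$ decreases. By \eqref{eq:blowdown}, $\phi^\eta\to-\infty$ uniformly as $r\to\infty$, which gives (1).

Consider a side that comes from a wall $a_j$ with $h(a_j)=1$. There $\phi^\eta=\psi_1(r,a_j\pm\eta)-\psi_2(r,a_j)$. If $j\in\{0,n\}$, this is at most $0$, which gives (3). If $j\in J$, let $\delta_j$ be the deficit of $v_1$. The Lipschitz bound gives, for $r\ge R$,
\[
\phi^\eta\le\big(r-\delta_j(R)+\eta R\big)-(r-d_j)=d_j-\delta_j(R)+\eta R.
\]
This is less than $\theta$ for a fixed large $R$ and all small $\eta$, which gives (2). The case $h(a_j)=-1$ is symmetric.

\emph{Pieces between the midlines of wide gaps $j$ and $j+1$.} Suppose that $j$ is even and $\chi_B=0$, and shift $v_2$. The functions $g_j$ and $g_{j+1}$ increase in $y$ on this piece. So Lemma \ref{lem:shift} gives $u^\eta\le\sigma_B+o(1)$ as $z\to-\infty$ wherever $|y-a_j|\ge2\eta$.

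For the remaining $y$, both $v_1$ and $v_2$ increase on $[y,y+\eta]$ when $z\ll0$. One endpoint $y'$ of this interval satisfies $|y'-a_j|\ge\eta/2$, and so $u^\eta(y,z)\le u(y',z)=\sigma_B+o(1)$. Hence $\chi(u^\eta)=0=\chi_B$ for $z\ll0$, which gives (1). If $j$ is even and $\chi_B=1$, shift $v_1$ and reverse the inequalities. For odd $j$, interchange the two choices.
\end{proof}

\section{Existence of Trombones}

\subsection{Barriers and wide gaps}

In this subsection all gaps are wide and $c_1,\dots,c_n\in\R$ are given. We extend $g_i$ to $S$ by $-\infty$ if $i$ is odd and by $+\infty$ if $i$ is even. This makes $g_i+c_i$ a subsolution for odd $i$ and a supersolution for even $i$. Barriers on the opposite side are obtained by bending and slightly widening each grim reaper.

\begin{lemma}[Barriers]\label{lem:barrier}
For each odd $i$ there is a function $q_i:S\to(0,\infty]$, infinite on the other odd gaps, such that:
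\begin{enumerate}[\upshape(i)]
\item $q_i>g_i+c_i$ on gap $i$, and $q_i-g_i\to c_i$ there as $z\to-\infty$, locally uniformly in $y$;
\item $q_i$ is bounded near each point of $S$ with $a_{i-1}\le y\le a_i$ and $z\ll0$;
\item the minimum of $q_i$ and the neighboring functions $g_{i\pm1}+c_{i\pm1}$ is a supersolution on $S$.
\end{enumerate}
For even $i$ there is a function $q_i:S\to[-\infty,0)$ with the symmetric properties.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_i=1/\cos\theta$ with $0<\theta<\pi/2$, and put $\ell=x\sin\theta+z\cos\theta$. Translate, and dilate by $1/\kappa$, so that the speed of translation becomes $\kappa$ and the region $\{x\le g_i+c_i\}$ becomes
\[
K=\{|y|<\pi/2,\ \cos y\ge e^{\ell}\}.
\]
For suitable positive constants, each neighboring region $\{x\ge g_{i\pm1}+c_{i\pm1}\}$ contains in its interior the points on its side of $K$ that satisfy
\begin{equation}\label{eq:neighbor}
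C e^{\lambda(z-t_{i\pm1}x)}\le|y|-\pi/2\le c_0.
\end{equation}
Fix $\beta>0$ smaller than $\cos\theta$ and than these values of $\lambda$.

\emph{The bent ridge.} For small $b>0$, solve $\omega'=b(\omega-\theta)(\pi-\omega)$ with $\omega(0)=\pi/2$. Let $\Gamma(s)$ be a curve in the $(x,z)$-plane with $\Gamma'=(-\cos\omega,\sin\omega)$. It is convex with curvature $\omega'$, and we position it so that its asymptotes are $\{\ell=0\}$ and $\{z=0\}$. We take $b$ so small that
\begin{equation}\label{eq:b}
\omega'\le1,\qquad 1-\kappa\cos\omega-2\omega'\ge b(\omega-\theta),\qquad b(\pi-\theta)\le\beta\sin\theta.
\end{equation}
Let $\varrho(x,z)$ be the signed distance to $\Gamma$, negative on the convex side. Then $\varrho\ge\max\{-\ell,z\}$. Where $\varrho\ge-\frac12$, it is smooth and satisfies
\[
D\varrho=-(\sin\omega,\cos\omega),\qquad |D^2\varrho|\le2\omega',
\]
with $\omega$ evaluated at the nearest point of $\Gamma$.

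For small $\mu>0$, put $E=e^{-\varrho}$, $\ve=\mu e^{\beta z}$, and
\[
Q=\{|y|\le\pi,\ -\ve/2\le\cos y\le E-\ve\}.
\]
This closed set is disjoint from $K$ and is mapped into itself by translations in the positive $x$-direction. On $Q$ we have $\ve/2\le E\le\min\{e^{\ell},e^{-z}\}$. It follows that $z$ is bounded above, that $\ve\le2\sqrt\mu$, and, since $\beta<\cos\theta$, that $x$ is bounded below on $Q$.

\emph{The face $\cos y=E-\ve$.} Here $E\le1+\ve$, so $\varrho\ge-\frac12$. The face is a graph in the $x$-direction, because $E_x>0$. Put $U=E-\ve$ and $N^2=1-U^2+|DU|^2=1+O(\ve)$. The level set form of the equation, applied to $\cos y-U$, shows that the face is a supersolution if the quantity
\[
\mathcal M=\frac{D^2U(DU,DU)-U|DU|^2}{N^2}-\Delta U+\kappa U_z
\]
is negative. The numerator vanishes when $\ve$ is replaced by $0$, since $|D\varrho|=1$. It is therefore $O(\ve E+\ve^3)$. Moreover,
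\[
-\Delta U+\kappa U_z=-E(1-\kappa\cos\omega-\Delta\varrho)-\beta(\kappa-\beta)\ve.
\]
By \eqref{eq:b}, with $C$ independent of $\mu$,
\[
\mathcal M\le-E\big(b(\omega-\theta)-C\ve\big)-\ve\big(\beta(\kappa-\beta)-C\ve^2\big).
\]
Let $\Gamma(s)$ be the nearest point. If $s\ge0$, then $\omega-\theta\ge\pi/2-\theta$. If $s\le0$, then $z\le C+s\sin\theta$ and $\omega-\theta\ge(\pi/2-\theta)e^{b(\pi-\theta)s}$, so $\ve\le C\mu(\omega-\theta)$ by \eqref{eq:b}. In both cases $\mathcal M<0$ when $\mu$ is small.

\emph{The faces $\cos y=-\ve/2$.} Here $\ve/2\le|y|-\pi/2\le\ve\le c_0$. Since $x$ is bounded below, $z$ is bounded above and $\beta<\lambda$, we have $e^{\lambda(z-t_{i\pm1}x)}\le C\ve$ on these faces. Now translate $Q$ far in the direction $(\cos\theta,0,-\sin\theta)$, which preserves $K$. Afterwards these faces satisfy \eqref{eq:neighbor}, and $Q$ lies in $\{x>0\}$ in the original coordinates.

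Define $q_i$ by $Q=\{x\ge q_i\}$ over $S$. We have just proved (iii). Properties (i) and (ii) hold because $Q\cap K=\varnothing$, and because $\ve\to0$ and $\varrho+\ell\to0$ as $z\to-\infty$ with $\ell$ bounded.
\end{proof}

\begin{proposition}[Wide gaps]\label{prop:wide}
If all gaps are wide, there is a trombone with any prescribed $c_1,\dots,c_n$. It satisfies
\begin{equation}\label{eq:avoid}
(-1)^{i-1}(v-g_i-c_i)\ge0\quad\text{on gap }i.
\end{equation}
\end{proposition}

\begin{proof}
Let $\overline v$ be the minimum of the $g_i+c_i$ with $i$ even and the $q_i$ with $i$ odd. Let $\underline v$ be the maximum of the remaining functions. By Lemma \ref{lem:barrier}, these are a supersolution and a subsolution with $\underline v\le\overline v$, and both are locally bounded for $z\ll0$.

On $S_k=(a_0,a_n)\times(-k,k)$, the function $\underline v$ is bounded above and $\overline v$ is bounded below. Affine functions of $y$ solve \eqref{eq:main}. Include $-k+\Lambda(y-a_0)$ in the minimum defining $\overline v$. If $n$ is odd, also include $-k+\Lambda(a_n-y)$ in that minimum. If $n$ is even, include $k-\Lambda(a_n-y)$ in the maximum defining $\underline v$. For large $\Lambda$ the two barriers remain ordered on $S_k$. After truncating them by large constants, Perron's method gives a solution $v_k$ between them. The boundaries of the graphs of the $v_k$ leave every compact set.

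Pass to a subsequence along which $\psi_k$ converges. Since $a_n-a_0>\pi$, every maximal geodesic of $S$ reaches the region $z\ll0$. There $v_k$, and hence $Dv_k$, is locally bounded. By Lemma \ref{lem:div}, $v_k$ subconverges to a solution with $\underline v\le v\le\overline v$, and its graph is proper by \eqref{eq:proper}. On each gap $v-g_i\to c_i$, so $V\to(h,h')$ there, and \eqref{eq:blowdown} follows.
\end{proof}

By Proposition \ref{prop:unique}, inequality \eqref{eq:avoid} holds for every trombone whose gaps are all wide.

\subsection{Compactness}

In the next two lemmas, $v_k$ is a sequence of trombones whose walls converge, and $t_i$ denotes the slopes of the limiting gaps.

\begin{lemma}[Tightness]\label{lem:tight}
Suppose that all gaps of each $v_k$ are wide. Suppose also that for each $0<j<n$, either $d_j(v_k)$ is bounded above, or $t_jt_{j+1}>0$ and $p_j(v_k)$ is bounded below. Then the sequence is tight.
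\end{lemma}

\begin{proof}
By Lemma \ref{lem:control}, it suffices to show that $\delta_j(r)/r\to0$ uniformly in $k$. This is clear under the first alternative.

Under the second, assume by symmetry that $j$ is even. Take any sequence of members of the family, again denoted $v_k$, and any $r_k\to\infty$. Translate $v_k$ upward by $\log r_k$, so that $p_j(v_k)\to\infty$. We must show that $\delta_j(1)\to0$ for the translated surfaces.

By \eqref{eq:avoid}, after adding constants, $v_k\to-\infty$ on gap $j$ and $v_k\to+\infty$ on gap $j+1$, locally uniformly. So there are points $q_k\to(a_j,0)$ with $v_k(q_k)=0$ and $\partial_yv_k(q_k)\ge0$, and necessarily $|Dv_k(q_k)|\to\infty$. The geodesic given by Lemma \ref{lem:div} cannot enter either gap, so it is the ray $y=a_j$. Hence every subsequential limit of $\psi_k$ equals $r$ on that ray, as required.
\end{proof}

\begin{lemma}[Limits of trombones]\label{lem:compact}
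Let $v_k$ be tight. Suppose that for each $0<j<n$, either $t_jt_{j+1}<1$ and $d_j(v_k)$ is bounded away from $0$, or $t_jt_{j+1}>0$ and $p_j(v_k)$ is bounded above. Then, after subtracting constants, $v_k$ subconverges to a trombone $v$. Along the subsequence, $d_j(v_k)\to d_j(v)$ whenever $t_jt_{j+1}<1$, and $p_j(v_k)\to p_j(v)$ whenever $t_jt_{j+1}>0$.
\end{lemma}

\begin{proof}
Pass to a subsequence with $\psi_k\to\psi$. The limit satisfies \eqref{eq:blowdown} and has unit slope along the two boundary rays.

We first show that its deficit $\delta_j$ is not identically zero for any $0<j<n$. Under the first alternative, this follows from the uniform tail bound in Lemma \ref{lem:decay}. Under the second, consider a fixed square $\{|y-a_j|\le1,\ |z-z_1|\le1\}$ with $z_1\ll0$. On it $v_k$ is monotone in $y$. By Lemma \ref{lem:shift} and the bound on $p_j(v_k)$, its oscillation there is bounded. So $Dv_k$ is bounded near the center of the square, and $\delta_j'>0$ there.

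Now suppose that $\psi$ has unit slope along a maximal geodesic $\gamma$ of $S$. This geodesic cannot end on a boundary ray away from $O$. Otherwise $\psi$ would have unit slope along a path with a corner, contradicting the Lipschitz bound. If $\gamma$ is a ray, then \eqref{eq:blowdown} shows that it is an interior wall with $\delta_j\equiv0$. If $\gamma$ is an entire line, then \eqref{eq:affine} shows that $\psi$ is linear on the sector of angle $\pi$ containing $\gamma$. By \eqref{eq:blowdown}, this sector is a gap, and both of its walls have zero deficit. One of them is interior, since $n\ge2$. Each case is impossible.

By Lemma \ref{lem:div} and \eqref{eq:proper}, $v_k$ subconverges to a trombone. The convergence of $d_j$ and $p_j$ follows from the uniformity in Lemmas \ref{lem:decay} and \ref{lem:shift}.
\end{proof}

\subsection{Gaps of width $\pi$}

\begin{proposition}[Existence]\label{prop:exist}
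There is a trombone with any walls and parameters as in Theorem \ref{thm:moduli}.
\end{proposition}

\begin{proof}
If $J=\varnothing$, apply Proposition \ref{prop:wide}. Otherwise, widen each gap of width $\pi$ to $\pi+1/k$, keeping the other widths. We continue to write $J$ for the original index set. Fix $k$ so large that the new slopes satisfy $t_jt_{j+1}<1$ for all $j\in J$.

For $\xi\in\R^J$, let $v^\xi$ be the trombone over the new walls whose parameters are $\xi_j$ for $j\in J$ and $p_j$ for $j\notin J$. Define $f:\R^J\to\R^J$ by
\[
f_j(\xi)=p_j+\log d_j(v^\xi).
\]
This map is continuous, by Lemmas \ref{lem:tight} and \ref{lem:compact} and Proposition \ref{prop:unique}. We claim that it has a zero.

If not, Brouwer's theorem gives, for each $L$, a point $\xi=Lf(\xi)/|f(\xi)|$ with $|\xi|=L$. At this point, each $j\in J$ satisfies
\[
\xi_j\ge0\ \text{ and }\ d_j(v^\xi)\ge e^{-p_j},\qquad\text{or}\qquad\xi_j\le0\ \text{ and }\ d_j(v^\xi)\le e^{-p_j}.
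\]
Take a sequence $L\to\infty$ along which each $j$ keeps the same alternative. Either alternative supplies one hypothesis of Lemma \ref{lem:tight} and one of Lemma \ref{lem:compact}. So a subsequence of the parameters $\xi$ converges in $\R^J$, which contradicts $|\xi|=L$.

Thus for every large $k$ there is a trombone $v_k$ over the widened gaps with $d_j(v_k)=e^{-p_j}$ for $j\in J$ and $p_j(v_k)=p_j$ for $j\notin J$. Lemmas \ref{lem:tight} and \ref{lem:compact} apply as $k\to\infty$, and the limit is the required trombone.
\end{proof}

\section{Classification of Simply Connected Translators}

Throughout this section, $\Sigma$ is a complete, embedded, simply connected, collapsed translator of finite entropy $n+1\ge3$, with walls $a_0\le\dots\le a_n$.

The curvature of $\Sigma$ is bounded. Indeed, a loop of $\Sigma$ in a small ball bounds a disc in $\Sigma$. This disc stays close to the ball, by comparison with planes and with the bowl soliton, and hence it stays inside the ball by convexity. So $\Sigma$ meets small balls in discs. Finite entropy bounds their area, and the curvature estimate of \cite{SS} for embedded minimal discs applies.

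\subsection{Structure at infinity}

The next lemma is a form of the wing decomposition of \cite{GMM1,GMM2}. We prove it because we need its uniformity. Exponential barriers like the one in the proof appear in \cite{GMM2}.

\begin{lemma}[Slices]\label{lem:slices}
For large $x$, the slices $\Sigma\cap\{x=\mathrm{const}\}$ vary by isotopy. Each of their components is either a \emph{strand}, along which $z$ is monotone, or an \emph{arch}, along which $z$ has one critical point, a maximum of height $\zeta(x)$. The strands and half-arches are $n+1$ \emph{legs}, of which the $j$-th tends to $y=a_j$ as $z\to-\infty$. Put $\zeta=\infty$ for a strand. Then:
\begin{enumerate}[\upshape(a)]
\item If an arch joins legs $i<j$, then $a_j-a_i=\kappa\pi\ge\pi$. As $x\to\infty$, $\Sigma$ converges near the top of this arch, after translations in $x$ and $z$, to a grim reaper over $(a_i,a_j)$. In particular, $\zeta'(x)$ tends to one of $\pm\sqrt{\kappa^2-1}$.
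\item Along points of leg $j$ with $x\to\infty$, $z$ bounded above and $\zeta(x)-z\to\infty$, the translates of $\Sigma$ converge to the plane $y=a_j$.
\end{enumerate}
The same holds as $x\to-\infty$. Finally:
\begin{enumerate}[\upshape(a)]
\setcounter{enumi}{2}
\item For $T\gg L\gg1$, the $n+1$ arcs of $\Sigma\cap\{|x|\le L,\ z=-T\}$ lie on a single boundary curve of $\Sigma\cap\{|x|\le L,\ |z|\le T\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=x\cos\theta+y\sin\theta$ with $\cos\theta\ne0$. Since $\Sigma$ is simply connected and $\cL\ell=0$, no level set of $\ell$ contains a closed curve. Let $\pm L$ be regular values of $\ell$ and let $T\gg L$. By (F2), the surface $\Sigma'=\Sigma\cap\{|\ell|\le L,\ |z|\le T\}$ meets $\{z=\pm T\}$ in a fixed number of arcs, along which $\ell$ is monotone from $-L$ to $L$.

Each component of $\Sigma'$ is a disc. Otherwise an inner boundary curve would bound a disc in $\Sigma$ containing points with $|\ell|>L$, against the maximum principle. Since $\Sigma$ is connected, the $n+1$ bottom arcs lie in one component when $L$ and $T$ are large, and this proves (c).

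By (F5) and Morse theory, $\chi(\Sigma')\ge0$ equals the number of arcs in $\Sigma'\cap\{\ell=-L\}$ minus the number of critical points of $\ell$, counted with multiplicity. The number of these arcs is bounded independently of $L$ and $T$. So $\ell$ has finitely many critical points on $\Sigma$.

Let $\Sigma_\infty$ be a connected limit of translates of $\Sigma$ along a divergent sequence. By (F5), no such $\ell$ has a critical point on $\Sigma_\infty$. Thus $\nu_3$ vanishes only where $\nu=\pm\ee_2$. Unless $\Sigma_\infty$ is a plane $y=\mathrm{const}$, those points are isolated, whereas zeros of $\nu_3$ are never isolated. By (F1), $\Sigma_\infty$ is therefore a plane, a grim reaper or a $\Delta$-wing.

It follows that for $x\ge L_0$ the slices are smooth, and all critical points of $z$ on them are nondegenerate maxima. Together with (F2), this gives the description by strands and arches. It also gives a bound $|\zeta'|\le\Lambda$ for the arches. The $j$-th legs form a graph $y=f(x,z)$ over $\{x\ge L_0,\ z<\zeta(x)\}$.

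Given a large $x_0$, put $z_0=\min\{\zeta(x_0),\Lambda x_0\}-1$ and $\Lambda'=\Lambda+1$. By (F2), the graph $f$ extends over
\[
R=\{x\ge0,\ z\le z_0-\Lambda'|x-x_0|\},
\]
and $|f-a_j|=o(1)$ on $R\cap\{x=0\}$ as $x_0\to\infty$. With $\beta=1/(1+\Lambda'^2)$, the function
\[
B=e^{\beta(z-z_0+\Lambda'(x-x_0))}+e^{\beta(z-z_0-\Lambda'(x-x_0))}
\]
satisfies $\cL B\le0$ on $\Sigma$, and $B\ge1$ on the sloping edges of $R$. For every $\ve>0$, the maximum principle gives $|f-a_j|\le o(1)+CB+\ve x$ on $R$. Here the inequality holds at infinity because either $\ve x$ exceeds the width of the slab, or $x$ is bounded and (F2) applies. Letting $\ve\to0$, we obtain
\[
|f(x_0,z)-a_j|\le o(1)+2Ce^{\beta(z-z_0)}.
\]
This proves (b). It also shows that every limit taken at the top of an arch is a grim reaper or a $\Delta$-wing over $(a_i,a_j)$.

If $\kappa=1$, the limit is the untilted grim reaper. If $\kappa>1$, any limit along critical points of $\zeta$ is a $\Delta$-wing, so all distant critical points of $\zeta$ are nondegenerate maxima. There is then at most one of them, and consequently no limit is a $\Delta$-wing. So $\zeta'$ accumulates only at $\pm\sqrt{\kappa^2-1}$, and (a) follows.
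\end{proof}

\subsection{Counting arcs}

\begin{proposition}[Graphicality]\label{prop:graph}
If $a_i-a_{i-1}\ge\pi$ for all $i$, then $\Sigma$ is a trombone with walls $a_0,\dots,a_n$, up to the reflection $x\mapsto-x$.
\end{proposition}

\begin{proof}
We first observe that an arch whose height does not tend to $+\infty$ joins consecutive legs. Otherwise it is wider than $\pi$, and by Lemma \ref{lem:slices}(a) it descends with asymptotic slope $t>0$. The legs that it encloses form narrower arches, which descend more slowly. They would eventually rise above it, which is impossible.

Suppose that $\nu_1$ vanishes somewhere. Its zeros are not isolated, while the points with $\nu=\pm\ee_2$ are. So there is a point with $\nu_1=0$ and $\nu_3\ne0$. This is a critical point of
\[
F=z-\log\sin(y-b)\qquad\text{on }\Sigma\cap\{b<y<b+\pi\}
\]
for some $b$. The level sets of $F$ are grim reapers. By (F5), we may perturb $b$ so that neither $b$ nor $b+\pi$ is a wall. Let $c$ be the critical value.

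The set $Z=\Sigma\cap\{F=c\}$ is closed and lies in $\{z\le c\}$. It contains no loop: a loop would bound a disc in $\{b<y<b+\pi\}$, on which $F$ would have an interior extremum. Hence four divergent paths in $Z$ leave the critical point and are otherwise disjoint. Along each of them $|x|\to\infty$. Indeed, if $x$ stays bounded and $z\to-\infty$, then points of $\Sigma$ approach a wall, while points of $\{F=c\}$ approach $y=b$ or $y=b+\pi$. Thus
\begin{equation}\label{eq:four}
Z\cap\{|x|=L\}\ \text{ has at least four points for all large }L.
\end{equation}

Choose a sequence $L\to\infty$ along which each height $\zeta(\pm L)$ either tends to $+\infty$ or is bounded above. In the second case, call the arch \emph{low}. Low arches join consecutive legs. By Lemma \ref{lem:slices}(b), all other legs are nearly vertical and close to their walls in $\{z\le c\}$. There are two cases.

\emph{The interval $(b,b+\pi)$ contains a wall $a_j$.} It contains only one. In each of the two slices, $Z$ can then meet only leg $j$ or a low arch containing that leg. In either case $Z$ meets a single arc in $\{b<y<b+\pi\}$, and we claim that $F$ is strictly monotone along this arc for large $L$.

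This is clear where the arc is close to the plane $y=a_j$. Elsewhere it is close to a grim reaper, say over $(a_j,a_{j+1})$. Put $s=y-a_j$. The derivative of $F$ in $y$ along that grim reaper is
\[
\kappa\cot(s/\kappa)-\cot(s+a_j-b)\ge\cot s-\cot(s+a_j-b)>0,
\]
and it tends to $+\infty$ as $y\to b+\pi$. This proves the claim, so $Z$ has at most one point in each slice.

\emph{The interval contains no wall.} Then $Z$ can meet only a low arch over a wide gap containing $[b,b+\pi]$. The height of such an arch tends to $-\infty$, and its slope over $[b,b+\pi]$ is bounded. So $F=c$ holds only near $y=b$ and near $y=b+\pi$, once near each. By Lemma \ref{lem:slices}(c), and because $n\ge2$, the same two legs cannot be joined by arches in both slices. So $Z$ has at most two points in total.

Both cases contradict \eqref{eq:four}. Hence $\nu_1$ never vanishes. Since $\Sigma$ separates $\R^3$, each line parallel to the $x$-axis meets it at most once. By Lemma \ref{lem:domain}, $\Sigma$ is the graph of a function $v$ over a strip.

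By (F2) and Lemma \ref{lem:slices}, every limit of $\Sigma$ along points with $z\to-\infty$ is a plane $y=a_j$ or a grim reaper over a gap, and each of these planes occurs. So the strip is $S$, and every limit of $V(y_k,z_k)$ with $y_k\to y$ and $z_k\to-\infty$ equals $\pm(h(y),h'(y))$. The vector $(h,h')$ never vanishes, so by continuity the sign is always the same. Replacing $v$ by $-v$ if necessary, the sign is $+$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The implication (i)$\Rightarrow$(iv) is Proposition \ref{prop:graph} when the entropy is at least $3$, and Chini's theorem \cite{Chi} otherwise. The implication (iv)$\Rightarrow$(iii) is clear, and (iii)$\Rightarrow$(ii) is (F3).

To prove (ii)$\Rightarrow$(i), suppose that two consecutive walls are at distance $g\in[0,\pi)$. For large $s$, remove from the two corresponding sheets of $\Sigma+s\ee_3$ the parts with $|x|\le L$ and $\ve\le r\le1$. Their total area in Ilmanen's metric is $4L(1-\ve)+o(1)$. Join the two sheets instead by the cylinders over the flat chords at $r=\ve$ and $r=1$, together with two pieces in the planes $x=\pm L$. The added area is at most $4L(1+\ve)\sin(g/2)+2g+o(1)$. This is smaller when $\ve$ is small and $L$ is large, so $\Sigma$ is not minimizing.
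\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}]
Existence is Proposition \ref{prop:exist}, and uniqueness is Proposition \ref{prop:unique}. By (F3), a trombone satisfies the hypotheses of (F2), and by Theorem \ref{thm:class} its limit planes have multiplicity one. As $z\to-\infty$, we have $(-1)^{i-1}v\to+\infty$ on gap $i$. By Lemma \ref{lem:domain}, $v$ has the opposite infinite values on the boundary lines of the first and last gaps. So the limit planes are exactly $y=a_0,\dots,y=a_n$, and the entropy is $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $\cP_{w_1,w_2}$ be the trombone with walls $-w_1,0,w_2$ and $p_1=0$. Since vertical translation adds a constant to $p_1$, every trombone with these walls is a translate of it.

Now let $\Sigma$ have entropy $3$. The two slices $x=\pm L$ have the same number of strands, namely the number of limit planes as $z\to+\infty$. This number is $1$ or $3$. If it were $3$, the three bottom arcs in Lemma \ref{lem:slices}(c) would lie on three different boundary curves. So each slice has one strand and one arch.

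Each arch joins consecutive legs, because it cannot enclose a strand. By Lemma \ref{lem:slices}(c), the two arches join different pairs of legs. Lemma \ref{lem:slices}(a) then gives $a_1-a_0\ge\pi$ and $a_2-a_1\ge\pi$. By Proposition \ref{prop:graph}, $\Sigma$ is one of the $\cP_{w_1,w_2}$, up to a translation and $x\mapsto-x$.

A pitchfork of width $w$ is simply connected, has entropy $3$ and has walls $-w,0,w$, so it is $\cP_{w,w}$. Finally, Schwarz reflection in a vertical line of $\cP_{w_1,w_2}$ would reverse the order of its walls, which forces $w_1=w_2$.
\end{proof}

\section{Applications}

Complete translating graphs in the vertical direction were classified in \cite{HIMW}. Graphs in other directions were studied in \cite{GMM1}, and those lying in a half-slab were classified in \cite{GMM2}. Theorem \ref{thm:class} and (F3) give the full classification in a slab, with no assumption on topology or entropy.

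\begin{corollary}[Graphs in any direction]
A complete, connected, collapsed translator that is a graph in some direction is a vertical plane, a grim reaper, a $\Delta$-wing or, up to reflection, a trombone. Up to isometries, the trombones of entropy $n+1$ depend on $2n-2$ parameters: the $n$ widths $a_i-a_{i-1}\ge\pi$, and $p\in\R^{n-1}$ modulo $(1,\dots,1)$.
\end{corollary}

Since the entropy is an integer, Theorem \ref{thm:three} extends Chini's theorem by one step.

\begin{corollary}[Entropy below four]
A complete, embedded, simply connected, collapsed translator of entropy less than $4$ is a vertical plane, a grim reaper, a $\Delta$-wing, or congruent to some $\cP_{w_1,w_2}$. In particular, it is area-minimizing in Ilmanen's metric.
\end{corollary}

It was left open in \cite[\S2]{GMM1} whether the pitchfork of width $\pi$ is a horizontal graph over the whole strip or only over a proper subdomain. By Theorem \ref{thm:three} it is a trombone, which answers the question.

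\begin{corollary}[The pitchfork of width $\pi$]
The pitchfork of width $\pi$ is the graph of a function $x=v(y,z)$ defined on all of $(-\pi,\pi)\times\R$.
\end{corollary}

\begin{remark*}
In entropy at least $4$, Theorem \ref{thm:class} does not cover simply connected translators with two walls at distance less than $\pi$. We have not been able to decide whether such translators exist. By Theorem \ref{thm:class}, they could be neither graphs nor area-minimizing. Translating helicoids have infinite entropy and lie outside the scope of this paper.
\end{remark*}

\end{document}
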